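\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\e}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
\newcommand{\dimh}{\dim_{\mathrm H}}
\newcommand{\dimp}{\dim_{\mathrm P}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1:} #2.\par}

\begin{document}
\title[Three-ends estimates for curved webs]{Three-ends estimates for curved webs and the discretised Elekes--Szab\'o problem}
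\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three projections of a planar Katz--Tao set of dimension $s\geq3/2$ along a curved web have dimensions summing to at least $s+1$, and that this is sharp. For smaller $s$ we improve the bilinear bound by an explicit amount of the correct order, using the three foliations to force rectangular non-concentration. As an application, we obtain the same bounds for the distances from a planar set to any three non-collinear points.
\end{abstract}
\maketitle

\section{Introduction}
A point of the plane is determined by two transverse projections, so one of the two images of a set has at least the square root of its size. A large part of discretised projection theory asks when this can be improved. We study the question for three nonlinear projections.

A \emph{web} on an open set $U\subset\R^2$ is a triple of smooth functions $\phi_1,\phi_2,\phi_3:U\to\R$ whose gradients are pairwise linearly independent at every point. Locally we may write $\phi_3=f(\phi_1,\phi_2)$. The web is \emph{curved} if
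\begin{equation}\label{eq.curv}
\partial_x\partial_y\log|f_x/f_y|\neq0
\end{equation}
everywhere. This says that the Blaschke curvature does not vanish, a condition which is independent of the order of the three functions \cite{BB}. Throughout we fix a curved web and a compact set $\Omega\subset U$.

Write $N_\de$ for the $\de$-covering number. A $\de$-separated set $P$ is a \emph{$(\de,s,C)$-KT set}, or Katz--Tao set, if $|P\cap B(p,r)|\leq C(r/\de)^s$ for all $p$ and all $r\geq\de$. When $C\sim1$ we call it a $(\de,s)$-KT set. If $P\subset\Omega$ has $\sim\de^{-s}$ points, then taking the projections two at a time gives the bilinear bound
\begin{equation}\label{eq.trivial}
N_\de(\phi_1(P))\,N_\de(\phi_2(P))\,N_\de(\phi_3(P))\gtrsim\de^{-3s/2}.
\end{equation}
For the flat web $(x,y,x+y)$, a square grid attains \eqref{eq.trivial}. That curvature rules this out was shown in \cite{RZ}, by an argument which rests ultimately on Bourgain's projection theorem \cite{Bou10}.

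\begin{theorem}[Raz--Zahl]\label{thm.rz}
Let $0<s<2$. There exists $c(s)>0$ such that, for $\de$ small enough, every $(\de,s)$-KT set $P\subset\Omega$ with $|P|\sim\de^{-s}$ satisfies
\[
\max_i N_\de(\phi_i(P))\geq\de^{-s/2-c(s)}.
\]
\end{theorem}

This is the discretised form of a theorem of Elekes and Szab\'o \cite{ES} on finite sets and algebraic webs. In the finite setting there are explicit exponents. One of the images has size $\gtrsim|P|^{6/11}$, by Sharir and Solymosi \cite{SS} for distances from three points and by Raz, Sharir and de Zeeuw \cite{RSZ} in general. Solymosi and Zahl \cite{SZ} later obtained $7/12$.

In the discretised setting, explicit exponents have been found for two neighbouring problems. In the Elekes--R\'onyai problem, $P$ is essentially a product $A\times B$ whose factors are assumed to be non-concentrated. Demeter and O'Regan \cite{DO1} reached the exponent $4/3$ for $f(x,y)=x(x+y)$; see also Pham \cite{Pha}. In the three-ends problem \cite{DO2}, $P$ is arbitrary but the projections are linear. Three separated directions then suffice for a gain, which is a power of the total number of directions.

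With exactly three projections and no product structure, we are not aware of an explicit value of $c(s)$ for any $s$. We determine the optimal one for $s\geq3/2$. For $s<3/2$ we fall short of this, and determine the optimal gain over \eqref{eq.trivial} only up to an absolute constant factor in the exponent.

\subsection{Projection theorems}
Set
\[
\fe(s)=\begin{cases}
30s/19,&0<s\leq19/16,\\
2s-1/2,&19/16\leq s\leq3/2,\\
s+1,&3/2\leq s\leq2.
\end{cases}
\]

\begin{theorem}\label{thm.main}
Fix $0<s\leq2$ and $\e>0$. Let $P\subset\Omega$ be a $(\de,s,\de^{-\e})$-KT set with $|P|\geq\de^{-s+\e}$. Then
\[
N_\de(\phi_1(P))\,N_\de(\phi_2(P))\,N_\de(\phi_3(P))\gtrsim_\e\de^{-\fe(s)+O(\e)}.
\]
\end{theorem}

For $s\geq3/2$ this is sharp for every curved web, however the exponent $s+1$ is shared between the three images; see Proposition \ref{prop.random}. In particular, the supremum of the admissible $c(s)$ in Theorem \ref{thm.rz} is $(2-s)/6$ in this range, if logarithmic Katz--Tao constants are allowed. For all $s$, any $c(s)<\min\{s,2-s\}/38$ is admissible. Some change of behaviour for small $s$ is unavoidable: in Section \ref{sect.examples} we show that the exponent $s+1$ fails for every web when $s<6/5$.

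We prove two more general statements. Call a Borel measure $\mu$ on $\R^2$ a \emph{$(\de,s)$-measure} if $\mu(B(p,r))\leq r^s$ for all $p$ and all $r\geq\de$.

\begin{proposition}\label{prop.small}
Let $0<s\leq4/3$ and $\e>0$. Let $\mu$ be a $(\de,s)$-measure and let $P\subset\Omega$ be a Borel set. Then
\[
\prod_{i=1}^3N_\de(\phi_i(P))\gtrsim_\e\mu(P)^3\,\de^{-30s/19+\e}.
\]
\end{proposition}

\begin{proposition}\label{prop.large}
Let $1\leq s\leq2$ and $\e>0$. Let $\mu$ be a $(\de,s)$-measure and let $P\subset\Omega$ be a Borel set. Then
\[
\prod_{i=1}^3N_\de(\phi_i(P))\gtrsim_\e\mu(P)^3\,\de^{-\min\{s+1,\,2s-1/2\}+\e}.
\]
\end{proposition}

Theorem \ref{thm.main} follows by taking $\mu$ to be $\de^{s+\e}$ times the counting measure on $P$.

\subsection{Dimension estimates}
We write $\dimh$ and $\dimp$ for Hausdorff and packing dimension. The latter appears because the three images have to be compared at a common scale.

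\begin{theorem}\label{thm.dim}
Let $E\subset U$ be a Borel set with $\dimh E=s>0$. Then
\begin{equation}\label{eq.dimsum}
\dimh\phi_1(E)+\dimp\phi_2(E)+\dimp\phi_3(E)\geq\fe(s).
\end{equation}
If $s\leq22/23$, then moreover one of these three dimensions is at least $6s/11$.
\end{theorem}

For $s\geq3/2$ there is equality in \eqref{eq.dimsum} when $E=\phi_1^{-1}(A)$ and $A\subset\phi_1(U)$ is a self-similar set of dimension $s-1$. The second assertion matches the finite exponent of \cite{SS,RSZ}.

\subsection{Distances from three points}
\begin{theorem}\label{thm.pins}
Let $q_1,q_2,q_3\in\R^2$ be non-collinear and put $\phi_i(p)=|p-q_i|$. Then both conclusions of Theorem \ref{thm.dim} hold for every Borel set $E\subset\R^2$ with $\dimh E=s>0$.
\end{theorem}

Thus, if $\dimh E=s\geq3/2$, the points $q$ for which $\{|p-q|:p\in E\}$ has packing dimension less than $(s+1)/3$ all lie on one line.

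\subsection*{Attribution}
The idea that three transverse families turn near-equality in the bilinear bound into non-concentration is due to Demeter and O'Regan, as is the rectangular Katz--Tao condition. Proposition \ref{prop.threeends} below is their one-rectangle count \cite[Proposition 3.3]{DO2}, carried out in a curved strip. The incidence theorem for curves which we then use is due to O'Regan, Wu and Yi \cite{OWY}, and builds on \cite{RW,WW,OPP}. Treating pairs of points on a common level curve as incidences is the method of \cite{SS,RSZ}; it was used in the discretised setting in \cite{RZ,DO1}.

Section \ref{sect.large} is a high--low argument in the sense of \cite{GSW}. Trilinear smoothing inequalities for curved webs go back to Bourgain \cite{Bou88} and Christ \cite{Chr}, and the way we square the high-frequency term has a finite field counterpart in \cite{Tao}. We need a smoothing inequality with a specific exponent, and we prove it from scratch.

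\subsection*{Statement on the use of artificial intelligence}
The proofs and the text of this paper were produced by an AI system. No step relies on a computer calculation.

\section{Preliminaries}
We write $A\lesssim B$ if $A\leq CB$, where $C$ may depend on the web, on $\Omega$ and on fixed exponents. We write $A\les B$ if $A\lesssim_\e\de^{-O(\e)}B$, where $\e>0$ is arbitrarily small. We may assume that $\de$ is a small dyadic number.

Fix $p_0\in\Omega$ and subtract constants so that $\phi_i(p_0)=0$. Near $p_0$ we use the coordinates $(x,y)=(\phi_1,\phi_2)$, in which $\phi_3=f(x,y)$ with $|f_x|\sim|f_y|\sim1$. By the implicit function theorem there is a smooth function $G$ near the origin of $\R^3$ such that
\begin{equation}\label{eq.G}
f\bigl(x+h,\,y+hG(x,h,y)\bigr)=f(x,y),\qquad G(x,0,y)=-\frac{f_x}{f_y}(x,y).
\end{equation}
Let $J=[-c,c]$, where $c$ is a small dyadic constant. Given $0<\rho\leq2c$, define
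\begin{equation}\label{eq.curves}
g_{x,\tau}(y)=\tau G(x,\rho\tau,y),\qquad x,y\in J,\quad\tau\in[1/2,4].
\end{equation}
So the level curve of $f$ through $(x,y)$ also passes through $(x+\rho\tau,\,y+\rho g_{x,\tau}(y))$.

Following \cite{OPP}, we call a bounded subset of $C^2(J)$ a \emph{transversal family} if any two members $g,\bar g$ satisfy
\[
|g(y)-\bar g(y)|+|g'(y)-\bar g'(y)|\gtrsim\|g-\bar g\|_{C^2(J)}\qquad\text{for all }y\in J.
\]
The proofs of Propositions \ref{prop.small} and \ref{prop.large} use curvature only through the next lemma.

\begin{lemma}\label{lem.jets}
If $c$ is small enough, the following holds uniformly in $\rho$ and $y$. We have $|\partial_\tau g_{x,\tau}(y)|\sim1$, and the map
\[
(x,\tau)\mapsto\bigl(g_{x,\tau}(y),g_{x,\tau}'(y)\bigr)
\]
is bi-Lipschitz on $J\times[1/2,4]$. In particular its Jacobian has size $\sim1$, and the $g_{x,\tau}$ form a transversal family.
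\end{lemma}
\begin{proof}
Put $W=G_y/G$. At the origin $G\neq0$, and $W_x\neq0$ by \eqref{eq.curv}. Hence $|g_{x,\tau}|\sim|\partial_\tau g_{x,\tau}|\sim1$. Also $g_{x,\tau}'/g_{x,\tau}=W(x,\rho\tau,y)$. If the images of $(x,\tau)$ and $(\bar x,\bar\tau)$ are at distance $d$, it follows that
\[
|x-\bar x|\lesssim d+\rho|\tau-\bar\tau|,\qquad|\tau-\bar\tau|\lesssim d+|x-\bar x|,
\]
with constants independent of $c$. For small $c$ this gives $|x-\bar x|+|\tau-\bar\tau|\lesssim d$. Finally, $(x,\tau)\mapsto g_{x,\tau}$ is Lipschitz into $C^2(J)$, since $G$ is smooth.
\end{proof}

The same construction can be made for each ordering of $\phi_1,\phi_2,\phi_3$. Let $B_0$ be a ball about $p_0$ so small that, for every ordering, the coordinates map $2B_0$ into the interior of $J\times J$ in a bi-Lipschitz way. Finitely many such balls cover $\Omega$. We may therefore assume in Propositions \ref{prop.small} and \ref{prop.large} that $P\subset B_0$.

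We next state the two-ends Furstenberg inequality for transversal families, in the form which records the Katz--Tao constants. It is \cite[Theorem 1.5]{OWY}; see also Section 4.1 of that paper. The case of lines is due to Wang and Wu \cite{WW}.

\begin{theorem}\label{thm.twoends}
Let $0<t<2$ and $\sigma=\min\{t,2-t\}$, and let $\e>0$ be small. Let $\cG$ be a subset of a transversal family which is a $(\De,t,C)$-KT set in the $C^2$ metric. For each $g\in\cG$, let $Y(g)$ be a $(\De,\sigma,K)$-KT set of $\sim M$ dyadic $\De$-squares meeting the graph of $g$. Suppose that no ball of radius $\De^\e$ meets more than $\De^{\e^3}|Y(g)|$ of these squares. Then
\[
\Bigl|\bigcup_{g\in\cG}Y(g)\Bigr|\gtrsim_\e\frac{\De^{O(\e)}}{C\sqrt K}\,M^{3/2}\De^{t/2}|\cG|.
\]
The constants depend on the family only through its $C^2$ bound and its transversality constant.
\end{theorem}

Rectangular non-concentration removes the two-ends hypothesis; this is \cite[Theorem 4.4]{OWY}, and \cite[Theorem 2.3]{DO2} for lines. We need a version in which curves and points may be repeated, so we include the deduction.

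\begin{proposition}\label{prop.RKT}
Let $t,\sigma$ be as above, let $C,K\geq1$, and let $\De\in[\de,1]$ be dyadic. Let $\cG$ be a multiset of functions from a transversal family and let $\cQ$ be a multiset of points of $J\times\R$, both of cardinality at most $\de^{-O(1)}$. For $g\in\cG$, let $Y(g)\subset\cQ$ lie within $O(\De)$ of the graph of $g$. Suppose that, counting with multiplicity,
\begin{equation}\label{eq.rect}
\bigl|\{g\in\cG:|g(y_0)-u|\leq r,\ |g'(y_0)-v|\leq w\}\bigr|\leq C(\sqrt{rw}/\De)^t
\end{equation}
for all $y_0\in J$, $u,v\in\R$ and $\De\leq r\leq w$. Suppose also that each ball of radius $r\geq\De$ contains at most $K(r/\De)^\sigma$ points of each $Y(g)$. Then
\[
\Bigl(\sum_{g\in\cG}|Y(g)|\Bigr)^3\les C^2K\De^{-t}|\cG||\cQ|^2.
\]
\end{proposition}
\begin{proof}
Write $I=\sum_g|Y(g)|$. If $\De>c$, the claim follows from $|\cG|\lesssim C$ and $|Y(g)|\lesssim\min\{K,|\cQ|\}$. So let $\De\leq c$. After translating $\cQ$ vertically by a bounded multiple of $\De$ and keeping a fixed fraction of the incidences, each point of $Y(g)$ lies in a dyadic $\De$-square meeting the graph of $g$.

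By pigeonholing, there is a number $H$ such that $\ges I$ incidences come from the squares containing $\sim H$ points of $Y(g)$. Call this set of squares $Y'(g)$. It is a $(\De,\sigma,O(K/H))$-KT set, and $|\bigcup_gY'(g)|\lesssim|\cQ|/H$.

For each $g$, choose a dyadic square $S_g$ of side $L\in[\De,c]$ which maximises $L^{-\e}|Y'(g)\cap S_g|$. It contains $\gtrsim\De^\e|Y'(g)|$ of the squares. Pigeonholing again, we find $\cG'\subset\cG$ on which $L$ is constant and $|Y'(g)\cap S_g|\sim M$, with
\begin{equation}\label{eq.HM}
HM|\cG'|\ges I.
\end{equation}

Fix an $L$-square $S$, and let $\cG_S=\{g\in\cG':S_g=S\}$. Map $S$ to the unit square by a homothety, and put $\bar\De=\De/L$. The rescaled functions form a transversal family with comparable constants. Indeed, if $h$ is a difference of two members of $\cG_S$ and $\bar h$ is its rescaling, then $|\bar h|+|\bar h'|\gtrsim\|h\|_{C^2}\geq\|\bar h'\|_{C^1}$ at every point.

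By \eqref{eq.rect} with $r=Lw$, a $C^2$ ball of radius $w\geq\bar\De$ contains at most $CL^{-t/2}(w/\bar\De)^t$ rescaled functions. Repetitions are harmless in Theorem \ref{thm.twoends}. This is because passing to a $\bar\De$-separated subfamily with comparable multiplicities divides the cardinality and the Katz--Tao constant by the same factor, up to a logarithm.

By the choice of $S_g$, a ball of radius $\bar\De^\e$ meets $O(\bar\De^{\e^2}M)$ of the rescaled squares. So Theorem \ref{thm.twoends} applies, unless $\bar\De\gtrsim_\e1$, in which case its conclusion is trivial. Hence $S$ contains
\[
\ges\frac{L^{t/2}}{C\sqrt{K/H}}\,M^{3/2}\bar\De^{t/2}|\cG_S|
\]
squares of $\bigcup_gY'(g)$. Summing over $S$ and using \eqref{eq.HM},
\[
|\cQ|\ges\frac{\De^{t/2}}{C\sqrt K}(HM)^{3/2}|\cG'|\ges\frac{\De^{t/2}}{C\sqrt K}\,I^{3/2}|\cG|^{-1/2}.\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop.small}}\label{sect.small}
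\noindent\textit{Proof outline.}
If $\phi_3(P)$ is small, many pairs of points of $P$ lie on a common level curve of $\phi_3$. Such pairs are incidences between the curves \eqref{eq.curves}, indexed by pairs from $\phi_1(P)$, and points indexed by pairs from $\phi_2(P)$. To apply Proposition \ref{prop.RKT} we need these two images to be Katz--Tao sets, which is not among our hypotheses. The third foliation supplies this: a neighbourhood of a leaf of one foliation is crossed transversally by the other two, so the bilinear bound can be used inside it.

\subsection{Pre-processing}
This subsection applies to all $0<s\leq2$ and is used again in Section \ref{sect.large}. Write
\[
\eta=\mu(P),\qquad N_i=N_\de(\phi_i(P)),\qquad\Pi=N_1N_2N_3.
\]
We have $\eta\lesssim1$, and we may assume that $\eta>0$. For $P_1\subset P$, let $A_i\subset\de\Z$ be the set of left endpoints of the dyadic $\de$-intervals meeting $\phi_i(P_1)$, and put
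\[
n_i(r)=N_r(\phi_i(P_1)),\qquad m_i(r)=\max_{a\in\R}|A_i\cap[a,a+r]|.
\]

\begin{lemma}\label{lem.pruning}
There is a Borel set $P_1\subset P$ with $\mu(P_1)\ges\eta$ such that, for $\de\leq r\leq1$ and $i\neq j$,
\begin{align}
m_i(r)\,n_i(r)&\les N_i,\label{eq.uniform}\\
m_i(r)\,m_j(r)&\les\eta^{-1}r^sN_iN_j.\label{eq.bilinear}
\end{align}
\end{lemma}
\begin{proof}
Take dyadic scales $\de=r_0<\dots<r_k=1$ with $k\lesssim1/\e$ and $r_{l+1}/r_l\lesssim\de^{-\e}$. For $p\in P$ and each $i,l$, consider the dyadic $r_l$-interval containing $\phi_i(p)$, and count its dyadic $\de$-subintervals which meet $\phi_i(P)$. By pigeonholing, there is a set $P_1$ with $\mu(P_1)\ges\eta$ on which each of these counts is constant up to a factor of $2$.

If the count for $(i,l)$ is $\sim m$ on $P_1$, then $m_i(r_l)\lesssim m$ and $n_i(r_l)\lesssim N_i/m$. For $r_l\leq r\leq r_{l+1}$ we have $n_i(r)\leq n_i(r_l)$ and $m_i(r)\lesssim\de^{-\e}m_i(r_l)$. This proves \eqref{eq.uniform}.

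The set $P_1$ is covered by $O(n_i(r)n_j(r))$ balls of radius $r$, so $n_i(r)n_j(r)\ges\eta r^{-s}$. Together with \eqref{eq.uniform}, this gives \eqref{eq.bilinear}.
\end{proof}

We fix this $P_1$. The next statement is the three-ends step. Note that the constant $C_1$ is small when the bilinear bounds $N_1N_2\gtrsim\eta\de^{-s}$ and $N_1N_3\gtrsim\eta\de^{-s}$ are nearly attained.

\begin{proposition}\label{prop.threeends}
For $\{i,j,k\}=\{1,2,3\}$ and $r\geq\de$ we have
\[
m_i(r)\les C_i(r/\de)^{s/2},\qquad\text{where }C_i=\eta^{-1}\de^sN_i(N_jN_k)^{1/2}\gtrsim1.
\]
\end{proposition}
\begin{proof}
We may take $i=1$ and $r\leq1$. Let $I$ be an interval of length $r$. Tile $\R$ by intervals $I_l$ of length $r$, and cut the strip $P_1\cap\phi_1^{-1}(I)$ into the pieces
\[
S_l=P_1\cap\phi_1^{-1}(I)\cap\phi_2^{-1}(I_l).
\]
Each $S_l$ has diameter $O(r)$. Since $|f_x|\sim|f_y|\sim1$, the nonempty sets $\phi_3(S_l)$ lie in intervals of length $O(r)$ with bounded overlap. Writing $b_l=N_\de(\phi_2(S_l))$ and $c_l=N_\de(\phi_3(S_l))$, we therefore have $\sum b_l\lesssim N_2$ and $\sum c_l\lesssim N_3$.

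Now $\mu(S_l)\lesssim r^s$, and also $\mu(S_l)\lesssim\de^sb_lc_l$. Taking the geometric mean and applying Cauchy--Schwarz,
\[
\mu(P_1\cap\phi_1^{-1}(I))\lesssim(r\de)^{s/2}\sum_l(b_lc_l)^{1/2}\lesssim(r\de)^{s/2}(N_2N_3)^{1/2}.
\]
Hence $n_1(r)\ges\eta(r\de)^{-s/2}(N_2N_3)^{-1/2}$, and \eqref{eq.uniform} finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop.small}}
Let $\cP\subset A_1\times A_2$ be obtained by rounding the coordinates $(x,y)$ of the points of $P_1$ down to $\de\Z$. Then
\begin{equation}\label{eq.cP}
|\cP|\ges\eta\de^{-s},\qquad N_\de(f(\cP))\lesssim N_3.
\end{equation}
We state the incidence count with free parameters, since it is also needed for Theorem \ref{thm.dim}.

\begin{proposition}\label{prop.count}
Let $0<\alpha<1$, $0<\beta\leq\min\{s,2\alpha,2-2\alpha\}$ and $C,K\geq1$. Suppose that $A_1$ is a $(\de,\alpha,C)$-KT set, and that each fibre $\{y:(x,y)\in\cP\}$ is a $(\de,\beta,K)$-KT set. Then
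\[
\eta^7\de^{-6s}\les C^4K\de^{-2\alpha}N_1^2N_2^4N_3^3.
\]
\end{proposition}
\begin{proof}
Let $\cE$ be the number of pairs $(x,y),(x',y')\in\cP$ with
\begin{equation}\label{eq.pair}
|f(x,y)-f(x',y')|\leq\de.
\end{equation}
By \eqref{eq.cP} and Cauchy--Schwarz, $\cE\ges\eta^2\de^{-2s}/N_3$. So it is enough to prove that
\begin{equation}\label{eq.goal}
\cE^3\les\eta^{-1}C^4K\de^{-2\alpha}N_1^2N_2^4.
\end{equation}
The pairs with $x=x'$ contribute $O(|A_1|N_2)$ to $\cE$. This is acceptable, since $|A_1|\lesssim\min\{N_1,C\de^{-\alpha}\}$. By symmetry, it remains to prove \eqref{eq.goal} for the number $\cE_\rho$ of pairs with $\rho\leq x'-x<2\rho$, where $\rho\in[\de,2c]$ is dyadic.

\step{1}{Curves and points}
Put $\De=\de/\rho$, and write $x'=x+\rho\tau$ and $y'=y+\rho u$. By \eqref{eq.G}, the condition \eqref{eq.pair} implies that $|u-g_{x,\tau}(y)|\lesssim\De$. In particular $|y'-y|\lesssim\rho$.

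Let $\cG$ contain one copy of $g_{x,\tau}$ for each pair $x,x'\in A_1$ with $\rho\leq x'-x<2\rho$. Let $\cQ$ contain the point $(y,u)$ for each pair $y,y'\in A_2$ with $|y'-y|\lesssim\rho$. Let $Y(g_{x,\tau})$ consist of the points of $\cQ$ for which $(x,y),(x',y')\in\cP$ and \eqref{eq.pair} holds. Then $\cE_\rho=\sum_g|Y(g)|$. By \eqref{eq.bilinear} and $m_2(\rho)\lesssim N_2$,
\begin{equation}\label{eq.sizes}
|\cG||\cQ|^2\lesssim N_1m_1(\rho)\,N_2^2m_2(\rho)^2\les\eta^{-1}\rho^sN_1^2N_2^4.
\end{equation}

\step{2}{Rectangular non-concentration}
Consider the set on the left of \eqref{eq.rect}. By Lemma \ref{lem.jets}, on this set $x$ is confined to an interval of length $O(w)$. Once $x$ is fixed, $\tau$ is confined to an interval of length $O(r)$, and so $x'$ to one of length $O(\rho r)$. The set therefore has cardinality
\[
\lesssim C^2(w/\de)^\alpha(\rho r/\de)^\alpha=C^2\rho^{-\alpha}(\sqrt{rw}/\De)^{2\alpha}.
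\]
Next, for fixed $x,x',y$ there are $O(1)$ choices of $y'$ in \eqref{eq.pair}. So a ball of radius $r\geq\De$ contains
\[
\lesssim K(r/\de)^\beta\leq K\rho^{-\beta}(r/\De)^\sigma
\]
points of $Y(g)$, where $\sigma=\min\{2\alpha,2-2\alpha\}$.

\step{3}{Applying Proposition \ref{prop.RKT}}
With $t=2\alpha$, Step 2 and \eqref{eq.sizes} give
\[
\cE_\rho^3\les C^4\rho^{-2\alpha}\cdot K\rho^{-\beta}\cdot\De^{-2\alpha}\cdot\eta^{-1}\rho^sN_1^2N_2^4
=\rho^{s-\beta}\,\eta^{-1}C^4K\de^{-2\alpha}N_1^2N_2^4.
\]
Since $\beta\leq s$, this proves \eqref{eq.goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.small}]
Since $s\leq4/3$, we may take $\alpha=\beta=s/2$ in Proposition \ref{prop.count}. By Proposition \ref{prop.threeends}, its hypotheses hold with $C\les C_1$ and $K\les C_2$. Thus
\[
\eta^7\de^{-5s}\les C_1^4C_2N_1^2N_2^4N_3^3.
\]
The same holds after a cyclic permutation of the indices. We multiply the three inequalities and use $C_1C_2C_3=\eta^{-3}\de^{3s}\Pi^2$. This gives
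\[
\eta^{21}\de^{-15s}\les(C_1C_2C_3)^5\Pi^9=\eta^{-15}\de^{15s}\Pi^{19}.
\]
Hence $\Pi\ges\eta^{36/19}\de^{-30s/19}$, which suffices because $\eta\lesssim1$.
\end{proof}

\section{Proof of Proposition \ref{prop.large}}\label{sect.large}
For large $s$ we count the same pairs as in Section \ref{sect.small}, but against a kernel of mean zero. The incidence theorem is replaced by H\"ormander's theorem \cite{Hor}, which states the following. Let $\Phi$ and $b$ be smooth on $\R^2\times\R^2$, with $\Phi$ real, $b$ compactly supported, and $|\det\partial_X\partial_Y\Phi|\gtrsim1$ on the support of $b$. Then the operator with kernel $e^{i\lambda\Phi(X,Y)}b(X,Y)$ has norm $O(\lambda^{-1})$ on $L^2(\R^2)$. The constant depends only on the support, the lower bound, and finitely many derivatives of $\Phi$ and $b$.

Fix an even, non-negative $\psi\in C_c^\infty(\R)$ which has integral $1$ and is positive on $[-2,2]$. Write $\psi_r=r^{-1}\psi(\cdot/r)$, and use the same notation for other kernels. Put $\omega=\psi-\psi_2$.

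\begin{lemma}\label{lem.high}
Fix $a\in C_c^\infty(J\times J)$ and a dyadic $r\leq1$. Let $F_1,F_2\geq0$ have integral $O(1)$. Suppose that $F_i$ has integral at most $w_i(\rho)$ on each interval of dyadic length $\rho\geq r$. Let $H$ be the push-forward of $F_1(x)F_2(y)a(x,y)\,dx\,dy$ under $f$. Then
\[
\|H*\omega_r\|_2^2\lesssim\|F_1\|_\infty\|F_2\|_\infty\sum_{\substack{r\leq\rho\leq1\\ \rho\text{ dyadic}}}\Bigl(\frac r\rho\,w_1(\rho)w_2(\rho)\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume that $a$ is real and that $F_1,F_2$ vanish outside $J$. The kernel $k=\omega*\omega$ is smooth, even, compactly supported and of mean zero. We have
\[
\|H*\omega_r\|_2^2=\int F_1(x)F_1(x')F_2(y)F_2(y')\,a(x,y)a(x',y')\,k_r\bigl(f(x',y')-f(x,y)\bigr),
\]
where the integral is over all four variables. We will use that, for $\rho\geq r$,
\begin{equation}\label{eq.L2}
\iint_{|z-z'|\lesssim\rho}F_i(z)^2F_i(z')^2\,dz\,dz'\lesssim\|F_i\|_\infty^2w_i(\rho).
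\end{equation}

If $|x'-x|<r$, then $|y'-y|\lesssim r$ on the support of the integrand. This region has measure $O(r^2)$, and $|k_r|\lesssim r^{-1}$. By Cauchy--Schwarz and \eqref{eq.L2}, its contribution is bounded by the term $\rho=r$ of the sum.

By symmetry, it remains to consider $\rho\leq x'-x<2\rho$, where $\rho\in[r,2c]$ is dyadic. Put $\De=r/\rho$ and substitute
\[
x'=x+\rho\tau,\qquad y'=y+\rho u,\qquad u=g_{x,\tau}(y)+v.
\]
By \eqref{eq.G}, $f(x',y')-f(x,y)=\rho vD(x,\tau,y,v)$, where $D$ is an average of $f_y$ over a vertical segment. So $|D|\sim1$, and all derivatives of $D$ are bounded uniformly in $\rho$. The integrand vanishes unless $|v|\lesssim\De$, and hence unless $|u|\lesssim1$. Define
\[
\bF_1(x,\tau)=F_1(x)F_1(x+\rho\tau)1_{[1,2)}(\tau),\qquad\bF_2(y,u)=F_2(y)F_2(y+\rho u)1_{|u|\lesssim1}.
\]
By \eqref{eq.L2}, $\|\bF_i\|_2\lesssim\rho^{-1/2}\|F_i\|_\infty w_i(\rho)^{1/2}$. The contribution in question is $\rho\langle\bF_1,T\bF_2\rangle$, where
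\[
T\bF(x,\tau)=\iint\bF\bigl(y,g_{x,\tau}(y)+v\bigr)\,k_\De(vD)\,a^*(x,\tau,y,v)\,dv\,dy.
\]
Here $a^*$ is $a(x,y)a(x',y')$ times a smooth function of $\tau$ which is supported in $(1/2,4)$ and equal to $1$ on $[1,2]$. It therefore suffices to show that
\begin{equation}\label{eq.T}
\|T\|_{L^2\to L^2}\lesssim\De^{1/2}.
\end{equation}

Write $\bF(y,u)=\int\widetilde\bF(y,\xi)e^{i\xi u}\,d\xi$, so that $\|\widetilde\bF\|_2\sim\|\bF\|_2$. Then
\[
T\bF(x,\tau)=\iint e^{i\xi g_{x,\tau}(y)}\,b(x,\tau,y,\xi)\,\widetilde\bF(y,\xi)\,d\xi\,dy,
\]
where
\[
b(x,\tau,y,\xi)=\int k\bigl(vD(x,\tau,y,\De v)\bigr)\,a^*(x,\tau,y,\De v)\,e^{i\De\xi v}\,dv.
\]
Regard $b$ as a function of $x,\tau,y,\De$ and $\De\xi$. It is smooth in all these variables and Schwartz in the last one, uniformly in $\rho$. It vanishes when the last two are zero, because $k$ has mean zero. Hence $b$, and any derivative of $b$ formed from $\partial_x,\partial_\tau,\partial_y$ and $\xi\partial_\xi$, is
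\[
O\bigl(\min\{1,\De(1+|\xi|)\}\bigr).
\]

We split $T$ by a smooth dyadic partition in $\xi$. The part $|\xi|\lesssim1$ has norm $O(\De)$. On the part $|\xi|\sim\lambda\geq1$, substitute $\xi=\lambda\zeta$. The phase becomes $\lambda\zeta g_{x,\tau}(y)$. The mixed Hessian of $\zeta g_{x,\tau}(y)$ in the variables $(x,\tau)$ and $(y,\zeta)$ has determinant
\[
\zeta\,\frac{\partial(g_{x,\tau}'(y),\,g_{x,\tau}(y))}{\partial(x,\tau)},
\]
which has size $\sim1$ by Lemma \ref{lem.jets}. H\"ormander's theorem gives a factor $\lambda^{-1}$, and the substitution costs $\lambda^{1/2}$. So this part has norm $O(\lambda^{-1/2}\min\{1,\De\lambda\})$. Summing over dyadic $\lambda$ proves \eqref{eq.T}.
\end{proof}

\subsection{Proof of Proposition \ref{prop.large}}
We keep the notation of Lemma \ref{lem.pruning}.

\step{1}{A trilinear count at each scale}
Fix a non-negative $\chi\in C_c^\infty(2B_0)$ which equals $1$ on $\frac32B_0$, and put
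\[
\Lambda(F_1,F_2,F_3)=\int\chi(p)\prod_{i=1}^3F_i(\phi_i(p))\,dp.
\]
Let $\nu_i$ be $N_i^{-1}$ times the counting measure on $A_i$. For dyadic $r\in[\de,1]$, set
\[
F_i^r=\nu_i*\psi_r*\psi_r,\qquad\Lambda_r=\Lambda(F_1^r,F_2^r,F_3^r).
\]
We have $F_i^\de\gtrsim(\de N_i)^{-1}$ on the $\de$-neighbourhood of $\phi_i(P_1)$. So all three of these bounds hold on the $c'\de$-neighbourhood of $P_1$, for a small constant $c'$. This neighbourhood has area $\gtrsim\de^{2-s}\mu(P_1)$. Therefore
\begin{equation}\label{eq.ends}
\Lambda_\de\ges\frac{\eta\,\de^{-s-1}}{\Pi},\qquad\text{while}\qquad\Lambda_1\lesssim1.
\end{equation}

\step{2}{Comparing consecutive scales}
Write $\Pi(r)=n_1(r)n_2(r)n_3(r)$. We claim that
\begin{equation}\label{eq.increment}
|\Lambda_r-\Lambda_{2r}|\les\eta^{-1/4}r^{-5/4}\Pi(r)^{-1/2}.
\end{equation}
The difference is a sum of three terms. After reordering the $\phi_i$, each has the form $\Lambda(F_1,F_2,F_3^r-F_3^{2r})$, with $F_i\in\{F_i^r,F_i^{2r}\}$ for $i=1,2$. Moreover
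\[
F_3^r-F_3^{2r}=\omega_r*F_3,\qquad\text{where }F_3=\nu_3*(\psi_r+\psi_{2r}).
\]
Write $\chi(p)\,dp=a(x,y)\,dx\,dy$ in the coordinates of this ordering, and define $H$ as in Lemma \ref{lem.high}. Our term is then at most $\|H*\omega_r\|_2\|F_3\|_2$ in absolute value.

Each $F_i$ has integral $O(1)$, and by \eqref{eq.uniform},
\[
\|F_i\|_\infty\lesssim\frac{m_i(r)}{rN_i}\les\frac1{r\,n_i(r)}.
\]
The same bound holds for $\|F_3\|_2^2$. In Lemma \ref{lem.high} we may take $w_i(\rho)\sim m_i(\rho)/N_i$. Since $s\geq1$, \eqref{eq.bilinear} gives $w_1(\rho)w_2(\rho)\les\eta^{-1}\rho$, which offsets the loss near the diagonal. Hence
\[
\|H*\omega_r\|_2^2\,\|F_3\|_2^2\les\frac{\eta^{-1/2}r^{1/2}}{r^3\,\Pi(r)}.
\]
This proves \eqref{eq.increment}.

\step{3}{Iteration}
Call $\gamma\geq0$ \emph{admissible} if, for every $\e>0$, the bound $\Pi\gtrsim_\e\mu(P)^3\de^{-\gamma+\e}$ holds for all dyadic $\de$, all $(\de,s)$-measures $\mu$ and all Borel sets $P\subset B_0$. The admissible exponents form a closed interval containing $0$.

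Suppose that $\gamma\leq5/2$ is admissible. A $(\de,s)$-measure is also an $(r,s)$-measure for $r\geq\de$. Applying the hypothesis to $P_1$ at scale $r$, we get $\Pi(r)\ges\eta^3r^{-\gamma}$. We insert this in \eqref{eq.increment}, sum over $r$, and use \eqref{eq.ends}:
\[
\frac{\eta\,\de^{-s-1}}{\Pi}\les1+\eta^{-7/4}\sum_rr^{\gamma/2-5/4}\les\eta^{-7/4}\de^{\gamma/2-5/4}.
\]
Thus $\Pi\ges\eta^{11/4}\de^{-(s-1/4+\gamma/2)}$, and $s-1/4+\gamma/2$ is admissible.

Starting from $0$, this map produces the sequence $(2s-1/2)(1-2^{-n})$. If $s\leq3/2$, the sequence stays below $5/2$, so its limit $2s-1/2$ is admissible. If $s>3/2$, it eventually passes $5/2$. Then $5/2$ is admissible, and one more application with $\gamma=5/2$ gives $s+1$. \qed

\section{Proofs of Theorems \ref{thm.dim} and \ref{thm.pins}}
\begin{proof}[Proof of Theorem \ref{thm.dim}]
Let $0<s'<s$, and let $d_1,d_2,d_3$ be strictly larger than the three dimensions in \eqref{eq.dimsum}. By Frostman's lemma, a compact subset of $E$ carries a nonzero measure $\mu$ with $\mu(B(p,r))\leq r^{s'}$ for all $p,r$.

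For $i=2,3$, the set $\phi_i(E)$ is covered by countably many compact sets of upper box dimension less than $d_i$. So there is a compact $\Omega\subset E$ with $\mu(\Omega)>0$ and $N_\de(\phi_i(\Omega))\lesssim\de^{-d_i}$ for $i=2,3$ and all $\de\leq1$.

Given $\de_0>0$, cover $\phi_1(\Omega)$ by finitely many disjoint dyadic intervals with $\sum|I|^{d_1}<\de_0^{d_1}$. Whenever the intervals inside a dyadic interval $I_0$ have $\sum|I|^{d_1}>|I_0|^{d_1}$, replace them by $I_0$. This process stops, and all the final intervals are shorter than $\de_0$. Those of any given length $\de$ form a $(\de,d_1)$-KT set; this device is from \cite{KT}.

For some dyadic $\de<\de_0$, the set $P\subset\Omega$ of points which $\phi_1$ maps into the intervals of length $\de$ has $\mu(P)\gtrsim(\log1/\de)^{-2}$. It satisfies $N_\de(\phi_i(P))\lesssim\de^{-d_i}$ for all $i$. As $\de_0$ is arbitrary, Propositions \ref{prop.small} and \ref{prop.large} give $d_1+d_2+d_3\geq\fe(s')$. Since $\fe$ is continuous, \eqref{eq.dimsum} follows.

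Now let $s\leq22/23$, and suppose that all three dimensions are less than $6s/11$. We can then choose $s'$ and $d_1=d_2=d_3=\alpha$ above so that $s'/2\leq\alpha<6s'/11$. Note that $s'\leq\min\{2\alpha,2-2\alpha\}$.

By \cite[Lemma 3.13]{FO}, a bounded set of $s'$-dimensional Hausdorff content $\kappa$ contains a $(\de,s')$-KT set with $\gtrsim\kappa\de^{-s'}$ points. Replace $P$ by such a subset, and $\mu$ by a small constant times $\de^{s'}$ times its counting measure. Then $\eta\ges1$, the set $A_1$ is $(\de,\alpha)$-KT, and the fibres of $\cP$ are $(\de,s')$-KT. Proposition \ref{prop.count}, with $s'$ in place of $s$ and with $\beta=s'$, gives $\de^{-6s'}\les\de^{-11\alpha}$. This is false for small $\e$ and $\de$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.pins}]
Squaring the distances does not change any of the dimensions. After a similarity, $q_1=(0,0)$, $q_2=(1,0)$ and $q_3=(a,b)$ with $b\neq0$. The squared distances $x,y,z$ from $p=(p_1,p_2)$ form a web away from the three lines joining the $q_i$. From
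\[
2p_1=x-y+1,\qquad p_2^2=x-p_1^2,\qquad z=x-2ap_1-2bp_2+a^2+b^2,
\]
we find that $z=f(x,y)$ satisfies $f_x/f_y=\ell_2/\ell_1$, where
\[
\ell_1=ap_2-bp_1,\qquad\ell_2=(1-a)p_2-b(1-p_1).
\]
Here $\ell_i$ vanishes on the line through $q_i$ and $q_3$.

The expression \eqref{eq.curv} is a rational function of $p$, and we claim that it is not identically zero. The vector fields $\partial_x$ and $\partial_y$ are tangent to the circles about $q_2$ and $q_1$ respectively. So at a generic point of the line $\ell_1=0$ we have $\partial_x\ell_1\,\partial_y\ell_1\neq0$ and $\ell_2\neq0$. There $\partial_x\partial_y\log|\ell_1|$ has a double pole, while $\partial_x\partial_y\log|\ell_2|$ is smooth. This proves the claim. Hence the web is curved outside a proper real algebraic set $Z$.

If $\dimh(E\setminus Z)=s$, we apply Theorem \ref{thm.dim}. Otherwise $\dimh(E\cap Z)=s$. The set $Z$ is a finite union of points and connected analytic arcs, so one arc carries a part of $E$ of dimension $s$. At most one $\phi_i$ is constant on this arc, because circles with different centres share at most two points. The other two are locally bi-Lipschitz on the arc, outside a countable set. So two of the images have Hausdorff dimension at least $s$. Since $\fe(s)\leq2s$, both conclusions follow.
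\end{proof}

\section{The optimal exponent: examples and a question}\label{sect.examples}
\subsection{Examples}
Both constructions work for every web. We use the coordinates $(x,y)\in J\times J$.

\medskip\noindent\textbf{Random leaves.}
The following shows that Theorem \ref{thm.main} is sharp for $s\geq3/2$.

\begin{proposition}\label{prop.random}
Let $1\leq s\leq2$, and let $\alpha_1,\alpha_2,\alpha_3\in[0,1]$ have sum $s+1$. There is a $(\de,s,O(\log1/\de))$-KT set $P$ with $|P|\gtrsim\de^{-s}$ and $N_\de(\phi_i(P))\lesssim\de^{-\alpha_i}$ for $i=1,2,3$.
\end{proposition}
\begin{proof}
Give each point of $(\de\Z\cap J)^2$ the three labels $x$, $y$ and $\de\lfloor f(x,y)/\de\rfloor$. Select each possible label of type $i$ independently with probability $\de^{1-\alpha_i}$. Keep a point if all three of its labels are selected, which happens with probability $\de^{2-s}$.

Condition on $p$ being kept. Only $O(r/\de)$ points of $B(p,r)$ share a label with $p$. So the expected number of kept points in this ball is
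\[
\lesssim(r/\de)^2\de^{2-s}+r/\de\lesssim(r/\de)^s.
\]
By Markov's inequality, with conditional probability at least $1/2$ the following both hold. For every dyadic $r\in[\de,1]$, the ball $B(p,r)$ contains $\lesssim\log(1/\de)(r/\de)^s$ kept points. For each $i$, the number of selected labels of type $i$ is $O(\de^{-\alpha_i})$.

Let $P$ be the set of kept points $p$ for which this happens. Its expected size is $\gtrsim\de^{-s}$, so some outcome has the required properties.
\end{proof}

\noindent\textbf{Train tracks.}
Within distance $\sqrt\de$ of a leaf, every web looks flat at scale $\de$. To see this for the leaf $x=0$, first reparametrise $\phi_3$ so that $f(0,y)=y$. Then compose both $\phi_2$ and $\phi_3$ with a primitive of $1/f_x(0,y)$. In the new coordinates,
\[
f(x,y)=x+y+O(x^2).
\]

Let $0<s<2$. Let $D$ be an arithmetic progression of $\sim\de^{-s/4}$ terms spanning $[0,\sqrt\de]$, and let $Y$ be a progression of step $2\de^{\min\{s,1\}/2}$ spanning the range of $y$. We call $D\times(Y+D)$ a track. Its three projections have covering numbers $\lesssim|D|$, $|Y||D|$ and $|Y||D|$.

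If $s\leq1$, let $P$ be one track. If $s>1$, let $P$ be the union of tracks built along $\sim\de^{-(s-1)/2}$ equally spaced leaves. In both cases $P$ consists of $\sim\de^{-s/2}$ grids of diameter $\sim\sqrt\de$, so $|P|\sim\de^{-s}$. Each grid is a $(\de,s)$-KT set, and their positions form a $(\sqrt\de,s)$-KT set. So $P$ is $(\de,s)$-KT, and
\[
\prod_{i=1}^3N_\de(\phi_i(P))\lesssim\de^{-\max\{7s/4,\ 9s/4-1/2\}}.
\]
This exponent is smaller than $s+1$ exactly when $s<6/5$.

\subsection{A question}
Let $\fe^*(s)$ be the largest exponent which can replace $\fe(s)$ in Theorem \ref{thm.main}, for a given curved web. We have proved that
\begin{equation}\label{eq.twosided}
\fe(s)\leq\fe^*(s)\leq\min\bigl\{s+1,\ \max\{7s/4,\ 9s/4-1/2\}\bigr\}.
\end{equation}
The two sides agree for $s\geq3/2$. For all $s$ they give
\[
\tfrac3{38}\min\{s,2-s\}\leq\fe^*(s)-\tfrac{3s}2\leq\tfrac12\min\{s,2-s\}.
\]

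\begin{question}
Is the upper bound in \eqref{eq.twosided} the true value of $\fe^*(s)$ for $s<3/2$?
\end{question}

For $s\leq1$, a positive answer would give a projection of dimension at least $7s/12$, which is the exponent obtained for finite sets in \cite{SZ}.

\end{document}
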